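\documentclass[11pt, oneside]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Ax}{Ax}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Hull}{Hull}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm_intro}{Theorem}
\newtheorem{cor_intro}[thm_intro]{Corollary}
\newtheorem{quest_intro}[thm_intro]{Question}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\begin{document}

\title{On the simplicial volume of $4$-manifolds fibred over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The simplicial volume of a $3$-manifold fibring over the circle is not bounded in terms
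of the genus of the fibre. We prove that the opposite happens in dimension~$4$: the
simplicial volume of the total space of a broken Lefschetz fibration is at most linear in
the genus of the base and in the number of singular components, with a constant that
depends only on the genus of the fibres, and not on the monodromy. Every closed oriented
smooth $4$-manifold admits such a fibration.

As a corollary, once the fibre is fixed, the simplicial volume of a surface bundle over a
surface is comparable to its Euler characteristic. Moreover, for any surface bundle,
integration along the fibre sends bounded classes of degree $4$ to bounded classes. The
analogous statement is false in degree $3$ and in every degree $\geq 5$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a closed oriented surface of genus $g\geq 2$, and let $E\to B$ be an oriented
$F$-bundle over a closed oriented manifold. It is known that the simplicial volume of $E$
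satisfies $\|E\|\geq \|F\|\cdot\|B\|$ \cite{HK}. However, $\|E\|$ may be much larger than
this. If $M_n$ is the mapping torus of the $n$-th power of a pseudo-Anosov map, then
$\|M_n\|=n\|M_1\|>0$. If $N$ is a closed oriented hyperbolic manifold, then the bundles
$M_n\times N\to S^1\times N$ have unbounded simplicial volume too. Thus, when $\dim B=1$
or $\dim B\geq 3$, in general there is no upper bound for $\|E\|$ in terms of $F$ and $B$.

A natural question is what happens when $B$ is a surface. The monodromy may be as
complicated as one likes, and $E$ may contain $\pi_1$-injective hyperbolic $3$-manifolds
of arbitrarily large volume. In this paper we show that the simplicial volume stays
bounded nevertheless, and that this remains true if singular fibres are allowed.

Let $X$ be a closed connected oriented smooth $4$-manifold, and let $B$ be a closed
connected oriented surface. A \emph{broken Lefschetz fibration} is a smooth surjection
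$f\colon X\to B$ whose critical points are of two kinds: \emph{Lefschetz points}, modelled
on $(z_1,z_2)\mapsto z_1z_2$ (we impose no condition on orientations), and
\emph{indefinite folds}, modelled on $(t,x_1,x_2,x_3)\mapsto (t,x_1^2+x_2^2-x_3^2)$. We
always assume that the fibres are connected and that $f$ is injective on its critical set.
Surface bundles and Lefschetz fibrations are special cases. By a theorem of Baykur and
Saeki \cite{BS}, \emph{every} $X$ admits such a fibration over $S^2$ with at most one
circle of folds.

Our main result is the following:

\begin{thm_intro}\label{main:thm}
For every $g$ there is a constant $C_g$ with the following property. Let $f\colon X\to B$
be a broken Lefschetz fibration over a surface of genus $h$, with $\ell$ Lefschetz points,
$r$ circles of folds, and regular fibres of genus at most $g$. Then
\[
\|X\|\leq C_g\,(h+\ell+r+1)\ .
\]
\end{thm_intro}

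\begin{cor_intro}\label{bundle:cor}
Let $E\to B$ be an oriented bundle over a closed oriented surface, with fibre a closed
surface of genus $g\geq 2$. Then $\|E\|\leq C_g\|B\|$. In particular, if $B$ has genus at
least $2$, then
\[
6\chi(E)\ \leq\ \|E\|\ \leq\ C_g\,\chi(E)\ .
\]
\end{cor_intro}
\begin{proof}
If $h\geq 2$, then $h+1\leq 4h-4=\|B\|\leq\chi(E)$. If $h\leq 1$, pulling back $E$ by a
self-map of $B$ of degree $d$ gives $d\|E\|\leq 2C_g$ for every $d$, so $\|E\|=0$. The
lower bound is due to Bucher \cite{Bucher}.
\end{proof}

\begin{cor_intro}\label{genus:cor}
Let $X$ be any closed connected oriented smooth $4$-manifold, and let $g$ be the largest
genus of a fibre of a broken Lefschetz fibration $X\to S^2$ with at most one circle of
folds. Then
\[
\|X\|\leq C_g\,(\chi(X)+4g)\ .
\]
\end{cor_intro}
\begin{proof}
We have $\chi(X)=\ell+4-4g+2r$, hence $\ell+r+1\leq\chi(X)+4g$.
\end{proof}

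Thus the simplicial volume of a $4$-manifold is bounded by a function of its Euler
characteristic and of its broken genus (cf.\ \cite{Baykur}). Since blow-ups do not affect
the simplicial volume, Theorem~\ref{main:thm} also applies to Donaldson's pencils on
symplectic $4$-manifolds \cite{Donaldson}.

\begin{cor_intro}\label{gysin:cor}
Let $\pi\colon E\to B$ be an oriented bundle over any CW complex, with fibre a closed
surface of genus $g\geq 2$. If $u\in H^4(E;\R)$ is bounded, then its integral along the
fibre $\pi_!u\in H^2(B;\R)$ is bounded, and $\|\pi_!u\|_\infty\leq C_g\|u\|_\infty$. In
particular, this holds for the cup product of any two bounded classes of degree $2$.
\end{cor_intro}
\begin{proof}
An integral $2$-cycle $z$ in $B$ is the image of a fundamental cycle of a closed oriented
surface $\Sigma$ with $\|\Sigma\|\leq\|z\|_1$. Applying Corollary~\ref{bundle:cor} to the
pull-back of $E$ to each component of $\Sigma$, we get
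$|\pi_!u(z)|\leq C_g\|u\|_\infty\|z\|_1$. The inequality extends to rational and then to
real cycles, and the Hahn--Banach Theorem gives the conclusion.
\end{proof}

The examples above show that Corollary~\ref{gysin:cor} fails in degree $3$ and in every
degree $\geq 5$. For powers of the vertical Euler class, the boundedness of fibre
integrals is discussed in \cite[Section 6.7]{Morita} and \cite{Ham}.

Most of the literature on the simplicial volume of surface bundles over surfaces concerns
lower bounds \cite{HK,Bucher,BC}. As far as we know, no upper bound valid for all
monodromies was available, even with both genera fixed. The closest results are of two
kinds. The simplicial volume vanishes for surface bundles over the torus \cite{Bowden},
and more generally for mapping tori of $3$-manifolds \cite{BN}. For fixed genera there are
only finitely many \emph{atoroidal} bundles \cite{Bowditch,DF}. Theorem~\ref{main:thm} may
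also be compared with the inequality of Costantino--Thurston \cite{CT} and Gromov
\cite{Gromov09}, which bounds the simplicial volume of a $3$-manifold in terms of the
singularities of a generic map to the plane. There the fibres are circles, so they are
amenable and carry no interesting monodromy.

\subsection{Straightening along the fibres}

In their work on cup products of De Rham classes, Frigerio and Milizia \cite{FM} point out
that a straightening with bounded volumes does not suffice to handle products, because
mixed terms have to be controlled as well. We meet a similar difficulty. A triangulation
of $B$ decomposes the fundamental class of $X$ into terms of bidegree $(2,2)$, $(1,3)$ and
$(0,4)$. The mixed term lies over the edges of $B$. It involves $3$-chains joining two
pants decompositions of the fibre, and by Brock's theorem \cite{Brock} these chains cannot
be taken to have bounded norm.

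We do not try to estimate these chains. Given a bounded $4$-cocycle $c$, we construct a
\emph{natural} primitive of $c$ on them. It is additive up to a bounded error, and it is
compatible with cutting the fibre along curves and with filling punctures
(Proposition~\ref{eta:prop}). By naturality, the contributions of the edges cancel. The
construction is by induction on subsurfaces. At each stage we optimize over paths in a
hyperbolic graph, an idea that we borrow from Neumann--Reeves \cite{NR} and
Epstein--Fujiwara \cite{EF}.

The geometric input is the following statement. Let $Y$ be a surface of genus $g'$ with $n$
punctures and complexity $\xi(Y)=3g'-3+n\geq 1$. Let $\cX(Y)$ be the graph whose vertices
are the pants decompositions of $Y$, two of them being adjacent if they share a curve or
differ by an elementary move.

\begin{thm_intro}\label{loop:thm}
Let $D\colon\mathbb{N}\to\R$ be a function, and let $\beta$ be a real function on pairs of
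pants decompositions of $Y$. Suppose that $|\beta(x,y)+\beta(y,z)-\beta(x,z)|$ is at most
$D(0)$ if $x,y,z$ have a curve in common, and at most $D(k)$ if their pairwise
intersection numbers are at most $k$. Then, for every closed path $x_0,\dots,x_n=x_0$ in
$\cX(Y)$,
\[
\Big|\sum_{i=1}^n\beta(x_{i-1},x_i)\Big|\leq Cn\ ,
\]
where $C$ depends only on $Y$ and $D$.
\end{thm_intro}

This is closely related to Webb's linear isoperimetric inequality for the curve complex
\cite{Webb}. We give a different proof, which also covers the cases where the curve
complex is not simply connected.

Our argument gives no reasonable estimate for $C_g$, so we ask:

\begin{quest_intro}
Is there a universal constant $C$ such that $\|E\|\leq C\chi(E)$ for all aspherical
surface bundles over surfaces?
\end{quest_intro}

The Heegaard genus of a $3$-manifold does not bound its simplicial volume. Our method does
not decide the corresponding question in dimension $4$:

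\begin{quest_intro}
Is the simplicial volume of a closed oriented smooth $4$-manifold bounded by a function of
its trisection genus?
\end{quest_intro}

\section{Preliminaries}

All chains have real coefficients. Surfaces are connected, oriented and of finite type,
and their homeomorphisms preserve the orientation.

\subsection{Bounded cocycles}

For a set $T$, we denote by $C_\bullet(T)$ the complex of oriented chains of the full
simplex on $T$. Thus $[t_0,\dots,t_k]$ is alternating, and vanishes if two vertices
coincide. If a group $H$ acts on $T$, we endow the coinvariants $C_\bullet(T)_H$ with the
quotient $\ell^1$-norm.

Given maps $j,j'\colon T\to T'$, the \emph{prism operator} $P=P_{j,j'}$ sends
$[t_0,\dots,t_k]$ to the alternation of
$\sum_i(-1)^i[jt_0,\dots,jt_i,j't_i,\dots,j't_k]$. It satisfies
$\partial P+P\partial=j'_*-j_*$, it has norm at most $k+1$ in degree $k$, and it vanishes
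on every simplex on which $j$ and $j'$ agree. It passes to coinvariants when the maps are
equivariant.

For a connected manifold $N$, let $\Lambda(N)$ be the set of all orbits in $\widetilde N$
of abelian subgroups of $\pi_1(N)$. It contains $\widetilde N$, its stabilizers are
abelian, and every abelian subgroup fixes one of its points.

Let $X$ be as in the introduction, and set $\Gamma=\pi_1(X)$ and $\Omega=\Lambda(X)$. A
bounded cocycle $c$ on $C_4(\Omega)_\Gamma$ defines a bounded singular cocycle on $X$, by
evaluation on the vertices of lifted simplices. Since the stabilizers of $\Omega$ are
amenable, such cocycles compute $H^4_b(X)$ isometrically. By duality,
\[
\|X\|=\sup\{\langle c,[X]\rangle\ :\ \|c\|_\infty\leq 1\}
\]
(see \cite{Gromov82} and \cite[Chapters 4 and 7]{Frigerio}). Henceforth we fix such a
cocycle $c$ with $\|c\|_\infty\leq 1$, and an integer $g\geq 2$. The symbol $O(1)$ denotes
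a quantity bounded in absolute value by a constant that depends \emph{only on $g$}.

\subsection{Ideal chains}

We call a group $H$ \emph{admissible} if it is a free product of finitely many fundamental
groups of surfaces. Let $\Ax(H)$ be the set of maximal abelian subgroups of $H$, on which
$H$ acts by conjugation, and set $\bA_\bullet(H)=C_\bullet(\Ax(H))_H$.

\begin{lemma}\label{acyclic:lem}
If $H$ is admissible, then $H_k(\bA_\bullet(H))=0$ for every $k\geq 3$.
\end{lemma}
\begin{proof}
If $H$ is abelian, then $\Ax(H)$ is a point. Otherwise, the maximal abelian subgroups are
malnormal, and each of them is cyclic or is conjugate to a free factor $\mathbb{Z}^2$. As
$H$ is torsion-free, it acts freely on the simplices of positive dimension. Hence, in
degrees $\geq 2$, the complex $\bA_\bullet(H)$ computes the homology of $H$ relative to a
set of representatives $A$ of the orbits in $\Ax(H)$. Now $H_k(H)=0$ and $H_k(A)=0$ for
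$k\geq 3$, and $\bigoplus H_2(A)\to H_2(H)$ is injective. The long exact sequence
concludes the proof.
\end{proof}

Suppose that $H$ also comes with a homomorphism $\varphi\colon H\to\Gamma$. We set
\[
\bB_\bullet(H)=C_\bullet(\Ax(H)\times\Omega)_H\ .
\]
The first coordinate gives a chain map $\pr\colon\bB_\bullet(H)\to\bA_\bullet(H)$, and the
second one allows us to evaluate $c$ on $\bB_4(H)$. A \emph{labelling} is an equivariant
section $s\colon\Ax(H)\to\Ax(H)\times\Omega$ of the projection. Labellings exist, because
the stabilizer $A$ of a point $A\in\Ax(H)$ fixes a point of $\Omega$.

\begin{lemma}\label{thin:lem}
The map $\pr$ is a chain homotopy equivalence. Moreover:
\begin{enumerate}
\item a $2$-cycle $\zeta$ with $\pr\zeta=0$ bounds a chain $u$ with $\pr u=0$ and
$\|u\|\leq 3\|\zeta\|$;
\item a $3$-cycle $w$ with $\pr w=\partial\overline W$ bounds a chain of norm at most
$\|\overline W\|+4\|w\|$.
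\end{enumerate}
\end{lemma}
\begin{proof}
Let $s$ be a labelling, and let $P$ be the prism operator from $s\circ\pr$ to the
identity. Then $\pr\circ P=0$. We may take $u=P\zeta$ in (1), and $s_*\overline W+Pw$
in~(2).
\end{proof}

We say that a $3$-chain $u$ is \emph{thin} if $\pr u=0$ and $\|u\|=O(1)$. We write
$w\sim w'$ if $w-w'=u+\partial W$, where $u$ is thin and $c(W)=O(1)$. Since $c$ vanishes
on the $4$-cycles of $\bB_\bullet(H)$, Lemma~\ref{thin:lem} gives
\begin{equation}\label{sim:eq}
\partial W\sim 0\quad\Longrightarrow\quad c(W)=O(1)\ .
\end{equation}

Let $\rho\colon H\to H'$ be a homomorphism of admissible groups commuting with the maps to
$\Gamma$. There is a $\rho$-equivariant map $j\colon\Ax(H)\to\Ax(H')$, and $j(A)$ is
uniquely determined unless $\rho(A)$ is trivial. We denote by $j_*$ the induced maps on
$\bA_\bullet$ and $\bB_\bullet$. They preserve $c$, thin chains and the relation $\sim$.
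If $j'$ is another choice, then
\begin{equation}\label{invisible:eq}
c\circ P_{j,j'}=0\ ,
\end{equation}
because each simplex of a prism has two vertices with the same coordinate in $\Omega$.

\subsection{Pants decompositions}

Let $Q$ be a pair of pants, with boundary loops $\alpha_1,\alpha_2,\alpha_3$ such that
$\alpha_1\alpha_2\alpha_3=1$, and let $A_i=\langle\alpha_i\rangle$. The two ideal
triangles of the standard triangulation of $Q$ form a cycle
\[
z(Q)=\pm\big([A_1,A_2,A_3]-[A_1,A_2,\alpha_2\cdot A_3]\big)\in\bA_2(\pi_1Q)\ .
\]
The sign is dictated by the orientation, and the three boundary components play symmetric
roles.

If $x$ is a pants decomposition of a hyperbolic surface $Y$, we denote by
$z(x)\in\bA_2(\pi_1Y)$ the sum of the cycles $z(Q)$ over the pants of $x$. It has norm at
most $2|\chi(Y)|$. Under the identification in the proof of Lemma~\ref{acyclic:lem}, it
represents the image of the fundamental class of $Y$ relative to the punctures. In
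particular, its homology class does not depend on $x$. If $Y$ is not hyperbolic, then
$\bA_2(\pi_1Y)=0$. In this case we agree that $Y$ has just one pants decomposition $x$,
with $z(x)=0$.

Suppose that $\bar Y$ is obtained by filling some punctures of $Y$. After discarding
inessential and repeated curves, $x$ defines a pants decomposition $\bar x$ of $\bar Y$.

\begin{lemma}\label{pants:lem}
Let $\rho\colon\pi_1Y\to H$ be a homomorphism to an admissible group, and let
$j,j'\colon\Ax(\pi_1Y)\to\Ax(H)$ be $\rho$-equivariant. Then $P_{j,j'}z(x)=0$ and
$j_*z(x)=j'_*z(x)$. If $\rho$ is induced by filling punctures, then $j_*z(x)=z(\bar x)$.
\end{lemma}
\begin{proof}
Let $Q$ be a pair of pants of $x$. If $\rho$ kills a boundary loop of $Q$, say $\alpha_2$,
then $j$ and $j'$ both identify $A_3$ with $\alpha_2\cdot A_3$. So $j_*$, $j'_*$ and
$P_{j,j'}$ all vanish on $z(Q)$. Otherwise, $j$ and $j'$ agree on the vertices of $z(Q)$.
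This proves the first assertion. If $\bar Y$ is hyperbolic, then the pants of the second
kind are, up to isotopy, exactly the pants of $\bar x$. If it is not, there is nothing to
prove.
\end{proof}

\section{Loops of pants decompositions}

This section is devoted to the proof of Theorem~\ref{loop:thm}. We fix a surface $Y$ with
$\xi(Y)\geq 1$, and all constants are allowed to depend on $Y$. The graph $\cX(Y)$ is
quasi-isometric to the curve graph $\cC(Y)$, which is the Farey graph if $\xi(Y)=1$. It is
therefore Gromov hyperbolic \cite{MM1}.

\subsection{Subsurface projections}

Let $\cM$ be the graph of complete clean markings of $Y$ \cite{MM2}. It is connected and
locally finite, and the mapping class group acts on it properly and cocompactly. Each
marking has a \emph{base}, which is a pants decomposition. We denote by $\cM_\gamma$ the
set of markings whose base contains the curve $\gamma$, and by $N_R(\cM_\gamma)$ its
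$R$-neighbourhood.

A \emph{subsurface} $Z$ is connected, essential and not a pair of pants; annuli and $Y$
itself are allowed. We denote by $\pi_Z$ the projection to $\cC(Z)$, and by $d_Z(\mu,\nu)$
the diameter of $\pi_Z(\mu)\cup\pi_Z(\nu)$. A curve \emph{cuts} $Z$ if its projection is
not empty. For a set $\cA$ of markings, $\Hull_\theta(\cA)$ is the set of markings $\mu$
such that, for every $Z$, the projection $\pi_Z(\mu)$ lies within $\theta$ of a geodesic
joining two points of $\pi_Z(\cA)$.

We use the following known facts, where $M$ is a constant that also bounds the diameters
of all projections.
\begin{itemize}
\item[(P1)] If $Z\subsetneq Z'$ and $d_Z(\mu,\nu)>M$, then every geodesic of $\cC(Z')$
from $\pi_{Z'}(\mu)$ to $\pi_{Z'}(\nu)$ contains a curve that does not cut $Z$
\cite[Theorem 3.1]{MM2}.
\item[(P2)] If $Z$ and $Z'$ overlap, then
$\min\{d_Z(\mu,\partial Z'),d_{Z'}(\mu,\partial Z)\}\leq M$ \cite{Behrstock}.
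\item[(P3)] The distance from $\mu$ to $\cM_\gamma$ is bounded in terms of
$\sup d_Z(\mu,\gamma)$, where $Z$ ranges over the subsurfaces cut by $\gamma$, and
conversely \cite[Section 3]{BKMM}.
\item[(P4)] For every $n$ there is $\theta$ such that, if $|\cA|\leq n$, there is a
coarsely Lipschitz retraction $\cM\to\Hull_\theta(\cA)$, with constants depending only on
$n$ (\cite[Section 5]{BKMM}, \cite[Section 6]{BHS}).
\item[(P5)] For all $k>1$ and $t>0$ there is $N$ such that any set of more than $N$ curves
contains $k$ curves that are pairwise more than $t$ apart with respect to some $d_Z$
\cite{Watanabe}.
\end{itemize}

\subsection{Covering hulls by product regions}

\begin{lemma}\label{hull:lem}
For all $n$ and $\theta$ there are $R$ and $N$ with the following property. If
$|\cA|\leq n$ and $\pi_Y(\cA)$ has diameter at most $n$, then $\Hull_\theta(\cA)$ is
covered by at most $N$ of the sets $N_R(\cM_\gamma)$.
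\end{lemma}
\begin{proof}
Let $\mu\in\Hull_\theta(\cA)$. We look for a curve $\gamma$ such that, for every
subsurface $Z'$ cut by $\gamma$,
\begin{equation}\label{corner:eq}
d_{Z'}(\gamma,\mu)\leq T\qquad\text{and}\qquad \min_{\nu\in\cA}d_{Z'}(\gamma,\nu)\leq T\ ,
\end{equation}
where $T$ depends only on $n$ and $\theta$. This will suffice. By (P3), the first
inequality puts $\mu$ in $N_R(\cM_\gamma)$. By (P5) with $k=n+1$ and the pigeonhole
principle, only boundedly many curves satisfy the second one for all the $Z'$ they cut.

Fix $T_0$ much larger than $n$, $\theta$ and $M$. Call $Z$ \emph{far} if
$d_Z(\mu,\nu)>T_0$ for all $\nu\in\cA$; then $Y$ is not far. If no subsurface is far, any
base curve of $\mu$ works. Otherwise, let $Z$ be a maximal far subsurface, and let
$\gamma$ be an essential boundary curve of $Z$. A subsurface $Z'$ cut by $\gamma$ either
properly contains $Z$ or overlaps it.

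In the first case $Z'$ is not far, so $d_{Z'}(\mu,\nu)\leq T_0$ for some $\nu\in\cA$. By
(P1), $\gamma$ is within distance $1$ of a geodesic from $\pi_{Z'}(\mu)$ to
$\pi_{Z'}(\nu)$, and \eqref{corner:eq} follows.

In the second case, suppose first that $d_Z(\mu,\partial Z')\leq M$. Then
$d_Z(\nu,\partial Z')>M$ for all $\nu\in\cA$, so $d_{Z'}(\nu,\gamma)\leq M$ for all
$\nu\in\cA$ by (P2). As $\mu$ lies in the hull, \eqref{corner:eq} follows. Suppose instead
that $d_Z(\mu,\partial Z')>M$. Then $d_{Z'}(\mu,\gamma)\leq M$ by (P2). Since $\mu$ lies
in the hull and $Z$ is far, $\pi_Z(\cA)$ has diameter larger than $2M$. Hence some
$\nu\in\cA$ satisfies $d_Z(\nu,\partial Z')>M$, and so $d_{Z'}(\nu,\gamma)\leq M$.
\end{proof}

\subsection{Proof of Theorem~\ref{loop:thm}}

In this subsection, ``bounded'' means bounded in terms of $Y$, $D$ and, where it appears,
$R$. The hypothesis shows that $\beta(x,x)$ is bounded, and that so is
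$\beta(x,y)+\beta(y,x)$ for adjacent $x,y$. Hence we may assume that $\beta$ is
antisymmetric. Taking bases, we regard $\beta$ as a function on pairs of markings.

For $\mu,\nu\in N_R(\cM_\gamma)$, we choose $\mu',\nu'\in\cM_\gamma$ within distance $R$
of $\mu,\nu$, and we set
\[
\beta_\gamma(\mu,\nu)=\beta(\mu,\mu')+\beta(\mu',\nu')+\beta(\nu',\nu)\ .
\]
The following assertions hold up to a bounded error, directly by the hypothesis on
$\beta$. The function $\beta_\gamma$ does not depend on the choices, and is a cocycle on
$N_R(\cM_\gamma)$. It agrees with $\beta$ on pairs in $\cM_\gamma$, and on pairs at
bounded distance.

\begin{lemma}\label{overlap:lem}
If $\mu,\nu\in N_R(\cM_\gamma)\cap N_R(\cM_\delta)$, then
$\beta_\gamma(\mu,\nu)-\beta_\delta(\mu,\nu)$ is bounded.
\end{lemma}
\begin{proof}
The triples $(\mu,\gamma,\delta)$ with $\mu\in N_R(\cM_\gamma)\cap N_R(\cM_\delta)$ form
finitely many orbits under the mapping class group. If $\gamma$ and $\delta$ are disjoint,
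it follows that $\mu$ and $\nu$ are boundedly close to $\cM_\gamma\cap\cM_\delta$. We may
then use the same $\mu',\nu'$ for both curves. If $\gamma$ and $\delta$ fill $Y$, their
common stabilizer is finite. So $\mu$ and $\nu$ are at bounded distance, and both numbers
are close to $\beta(\mu,\nu)$. In the remaining case, let $\varepsilon$ be an essential
boundary curve of the subsurface filled by $\gamma$ and $\delta$. By the finiteness of the
orbits, $\mu$ and $\nu$ are boundedly close to $\cM_\varepsilon$, and we apply the first
case twice.
\end{proof}

By hyperbolicity, a closed path of length $n$ in $\cX(Y)$ is a sum of at most a constant
times $n$ closed paths of bounded length. So it suffices to bound the sum of $\beta$ along
a closed path of bounded length. We lift it to a closed sequence $\kappa$ of markings, of
bounded length, in which consecutive terms share a base curve or are adjacent in $\cM$.
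Let $\cA$ be the set of these markings, and let $\theta$ be given by (P4).

Let $\mathcal{G}$ consist of the curves provided by Lemma~\ref{hull:lem} and of the base
curves of the markings in $\cA$. This set has bounded cardinality. Let $L_R$ be the union
of the full simplices on the sets $N_R(\cM_\gamma)$, $\gamma\in\mathcal{G}$. We claim that
$\kappa$ is null-homologous in $L_R$, for some bounded $R$.

Let $\mu,\nu\in\cM_\gamma$ be consecutive terms of $\kappa$. Retracting a path of $\cM$,
we join them by a sequence with bounded steps in $\Hull_\theta(\{\mu,\nu\})$. By (P3),
this sequence lies in $N_R(\cM_\gamma)$ if $R$ is large enough. Thus $\kappa$ is
homologous in $L_R$ to a closed sequence with bounded steps in $\Hull_\theta(\cA)$. Since
the mapping class group is finitely presented, this sequence bounds a triangulated disc
whose vertices are markings and whose triangles have bounded diameter. By (P4), we may
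assume that all the vertices lie in $\Hull_\theta(\cA)$. After enlarging $R$, all the
triangles belong to $L_R$, and the claim is proved.

Let us say that two markings have the same type if they belong to the same sets
$N_R(\cM_\gamma)$, $\gamma\in\mathcal{G}$. We send every vertex of $L_R$ outside $\cA$ to
a fixed representative of its type. This is a simplicial map of $L_R$ to itself that fixes
$\kappa$, and its image has at most $|\cA|+2^{|\mathcal{G}|}$ vertices. So $\kappa$ is
null-homologous in a subcomplex of bounded size, and therefore bounds in $L_R$ a chain of
bounded norm.

Finally, choose for each edge of $L_R$ a curve $\gamma\in\mathcal{G}$ for which
$\beta_\gamma$ is defined on it. This gives a $1$-cochain on $L_R$. By
Lemma~\ref{overlap:lem}, its coboundary is bounded, and it agrees with $\beta$ on the
edges of $\kappa$ up to a bounded error. Hence the sum of $\beta$ along $\kappa$ is
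bounded. This concludes the proof of Theorem~\ref{loop:thm}.

\section{A natural primitive}

A \emph{$\Gamma$-surface} is a surface $Y$ with $\chi(Y)\geq 2-2g$, together with a
homomorphism $\varphi\colon\pi_1Y\to\Gamma$. There are finitely many topological types of
such surfaces. We write $\bA_\bullet(Y)$ and $\bB_\bullet(Y)$ for the complexes associated
to $\pi_1Y$.

An \emph{isomorphism} $(Y,\varphi)\to(Y',\varphi')$ consists of an isomorphism
$\alpha\colon\pi_1Y\to\pi_1Y'$ induced by a homeomorphism, and of an element
$\tau\in\Gamma$ such that $\varphi'\circ\alpha=\tau\varphi\tau^{-1}$. Via
$(A,\omega)\mapsto(\alpha A,\tau\omega)$, it induces an isomorphism
$\bB_\bullet(Y)\to\bB_\bullet(Y')$ that preserves $c$.

We set $K=4g-4$.

\begin{defn}
A \emph{state} of a $\Gamma$-surface $Y$ is a pair $v=(x,\zeta)$, where $x$ is a pants
decomposition and $\zeta\in\bB_2(Y)$ is a cycle with $\pr\zeta=z(x)$ and
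$\|\zeta\|\leq K$. An \emph{arrow} from $(x,\zeta)$ to $(y,\zeta')$ is a chain
$w\in\bB_3(Y)$ with $\partial w=\zeta'-\zeta$. The two states are part of the data, and we
say that $w$ lies \emph{over} $(x,y)$.

A family of arrows is \emph{tame} if their norms are bounded and the triples
$(x,\pr w,y)$ fall into finitely many classes up to homeomorphism.
\end{defn}

Labellings provide states over every $x$. Any two states are joined by an arrow, which is
unique up to a boundary. By Lemma~\ref{thin:lem}, two states over the same $x$ are joined
by an arrow $u$ with $\pr u=0$ and $\|u\|\leq 6K$.

We need two operations on arrows.

\smallskip
\emph{Gluing.} Let $m$ be a non-empty multicurve in a hyperbolic $\Gamma$-surface $Y$. The
components $Z$ of $Y\setminus m$ are $\Gamma$-surfaces. Let $w_Z$ be an arrow of $Z$ from
$(x_Z,\zeta_Z)$ to $(y_Z,\zeta'_Z)$, and suppose that $\sum\|\zeta_Z\|\leq K$ and
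$\sum\|\zeta'_Z\|\leq K$. Then $\sum w_Z$ is an arrow of $Y$, which we call \emph{split}
along $m$. Using a labelling, one finds a split arrow over every pair of pants
decompositions containing $m$.

\smallskip
\emph{Filling.} A puncture of $Y$ is \emph{trivial} if $\varphi$ kills the loop around it.
Filling some trivial punctures gives a $\Gamma$-surface $\bar Y$. By
Lemma~\ref{pants:lem}, if $w$ is an arrow over $(x,y)$, then $j_*w$ is an arrow of
$\bar Y$ over $(\bar x,\bar y)$.

\smallskip
The choice of $j$ is harmless, here and for any homomorphism to an admissible group over
$\Gamma$. Indeed, $j'_*w-j_*w=P\zeta'-P\zeta+\partial Pw$. The chains $P\zeta$ and
$P\zeta'$ are thin by Lemma~\ref{pants:lem}, and $c(Pw)=0$ by \eqref{invisible:eq}.
Therefore
\begin{equation}\label{choice:eq}
j'_*w\sim j_*w\ .
\end{equation}

The following result is the key step in the proof of Theorem~\ref{main:thm}.

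\begin{prop}\label{eta:prop}
One can assign a real number $\eta(w)$ to every arrow $w$ of every $\Gamma$-surface, in
such a way that:
\begin{enumerate}
\item $\eta$ is invariant under isomorphisms, and $\eta(w+\partial W)=\eta(w)+c(W)$;
\item $\eta(w+w')=\eta(w)+\eta(w')+O(1)$, if $w'$ starts where $w$ ends;
\item $\eta$ is bounded on every tame family, by a constant depending only on $g$, on the
bound for the norms, and on the finitely many classes of triples;
\item $\eta(\sum w_Z)=\sum\eta(w_Z)+O(1)$ for every split arrow;
\item $\eta(j_*w)=\eta(w)+O(1)$ for every filling of trivial punctures.
\end{enumerate}
\end{prop}

We first record a consequence of (1)--(3). Two arrows $w,w'$ over the same pair are
related by $w'=u_1+w+u_2+\partial W$, where $u_1,u_2$ are thin arrows. If $w\sim w'$, then
$c(W)=O(1)$ by \eqref{sim:eq}. Hence, for arrows over the same pair,
\begin{equation}\label{eta-sim:eq}
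w\sim w'\quad\Longrightarrow\quad\eta(w)=\eta(w')+O(1)\ .
\end{equation}

We call $Y$ \emph{elementary} if it is not hyperbolic or is a pair of pants. We deal with
elementary surfaces first, and then argue by induction on $\xi(Y)$. Both cutting and
filling decrease the complexity.

\subsection{Elementary surfaces}

There is only one pants decomposition. So every arrow can be written as $w=u+\partial W$,
with $\pr u=0$ and $\|u\|\leq 6K$. We let $\eta(w)$ be the infimum of $c(W)$ over all such
expressions. By \eqref{sim:eq}, $\eta(w)=c(W)+O(1)$ whenever $w-\partial W$ is thin.
Properties (1), (2) and (5) follow at once. Property (3) follows from
Lemma~\ref{thin:lem}(2), and (4) is empty.

\subsection{Surfaces with trivial punctures}

Suppose that $Y$ is not elementary and has a trivial puncture. Let $\bar Y$ be obtained by
filling \emph{all} the trivial punctures, and set
\[
\eta(w)=\inf_j\eta(j_*w)\ .
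\]
By \eqref{choice:eq} and \eqref{eta-sim:eq}, every $j$ realizes the infimum up to $O(1)$.
Properties (1) and (2) are inherited from $\bar Y$. So is (3): by (1) we may assume that
the triples of the family belong to a finite list, and we fix one map $j$ for each
possible set of trivial punctures. Property (5) follows from (5) for the partially filled
surface, which fills further to $\bar Y$.

Let us prove (4). Let $w=\sum w_Z$ be split along $m$. In each $Z$, we fill the punctures
that become null-homotopic in $\bar Y$. We call the resulting surface $\bar Z$, and the
resulting arrow $\bar w_Z$. By induction, $\eta(\bar w_Z)=\eta(w_Z)+O(1)$. By
\eqref{choice:eq}, $j_*w$ is equivalent to the sum of the images of the $\bar w_Z$ in
$\bB_3(\bar Y)$.

Suppose that $\pi_1\bar Z$ is abelian. Then $\bar w_Z=u+\partial W$, with $u$ thin and
$c(W)=\eta(\bar w_Z)+O(1)$. By (1) and \eqref{eta-sim:eq}, removing this summand decreases
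$\eta(j_*w)$ by $\eta(\bar w_Z)+O(1)$. If $\bar Y$ is not hyperbolic, all summands are of
this kind and we are done. Otherwise, the remaining surfaces $\bar Z$ are, up to isotopy,
exactly the components of $\bar Y\setminus\bar m$, where $\bar m$ is the multicurve of
$\bar Y$ defined by $m$. If $\bar m$ is empty, there is nothing left to prove. If it is
not, we apply (4) to $\bar Y$.

\subsection{Surfaces without trivial punctures}

Suppose now that $Y$ is not elementary and has no trivial puncture, so that (5) is empty.
We define a graph whose vertices are the states of $Y$. Its oriented edges are called
\emph{steps}. Each step is an arrow with a \emph{price}, and there are three kinds:
\begin{itemize}
\item[(a)] arrows $u$ over a pair $(x,x)$ with $\pr u=0$ and $\|u\|\leq 6K$, of price $0$;
\item[(b)] split arrows $\sum w_Z$, with a given splitting, of price $\sum\eta(w_Z)$;
\item[(c)] only if $\xi(Y)=1$: arrows $\pm s_*\bar w$ over an edge of the Farey graph, of
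price $0$. Here $s$ is any labelling, and $\bar w$ is any image under a homeomorphism of a
chain with boundary $z(y)-z(x)$, fixed once and for all over one Farey edge $(x,y)$.
\end{itemize}
Isomorphisms preserve steps and prices. The opposite of a step is a step, whose price is
the opposite one up to $O(1)$. The graph of states is uniformly quasi-isometric to
$\cX(Y)$, so it is hyperbolic, with constant $O(1)$.

A \emph{primitive} is a linear map $b\colon\bB_3(Y)\to\R$ with $b(\partial W)=c(W)$ for
every $W$. By Lemmas~\ref{acyclic:lem} and~\ref{thin:lem}, primitives exist, and any two
of them differ by a coboundary. Given $b$, the \emph{weight} of a step $w$ of price $p$ is
$b(w)-p$. The weight $\beta(q)$ of a path $q$ is the sum of the weights of its steps, and
$|q|$ is their number. Replacing $b$ by $b+a\circ\partial$ adds $a(\zeta')-a(\zeta)$ to
the weight of every path from $(x,\zeta)$ to $(y,\zeta')$.

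\begin{lemma}\label{weight:lem}
There is a constant $L\geq 1$, depending only on $g$ and on the topological type of $Y$,
such that any two paths $q,q'$ with the same endpoints satisfy
\[
|\beta(q)-\beta(q')|\leq L\,(|q|+|q'|)\ .
\]
\end{lemma}
\begin{proof}
Since steps can be reversed, it suffices to bound the weight of a closed path linearly in
its length. This weight does not depend on $b$, so we may choose a convenient primitive.
Fix a labelling $s$, and a linear map $b_0\colon\bA_3(Y)\to\R$ with
$b_0\circ\partial=c\circ s_*$. Let $P$ be the prism operator from $s\circ\pr$ to the
identity. Then $b=b_0\circ\pr+c\circ P$ is a primitive, and
\begin{equation}\label{gauge:eq}
|b(w)-b_0(\pr w)|\leq 4\|w\|\ ,\qquad |b_0(\partial\overline W)|\leq\|\overline W\|\ .
\end{equation}
In particular, $b$ is $O(1)$ on thin chains.

Let $w$ be an arrow of a component $Z$ of the complement of a non-empty multicurve $m$. By
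(1), the number $b(w)-\eta(w)$ depends only on the two states. By (2) and (3), up to
$O(1)$ it depends only on the two pants decompositions. Summing over $Z$, we obtain a
function $\beta_m$ on pairs of pants decompositions containing $m$, well defined up to
$O(1)$. By (2), its coboundary is $O(1)$. By (4), if $m\subset m'$, then
$\beta_m=\beta_{m'}+O(1)$ wherever both are defined. (All these properties are used only
for surfaces of smaller complexity.)

If $x\cap y\neq\emptyset$, we set $\beta_0(x,y)=\beta_{x\cap y}(x,y)$. Otherwise, we set
$\beta_0(x,y)=b_0(\bar w(x,y))$, where $\partial\bar w(x,y)=z(y)-z(x)$. We choose these
chains by fixing one for each orbit of pairs, and translating it by homeomorphisms.

The coboundary of $\beta_0$ is $O(1)$ on triples with a common curve. Let us now consider
the triples whose pairwise intersection numbers are at most $k$. They form finitely many
orbits. For each side $(x,y)$ of a representative triple with $x\cap y\neq\emptyset$, fix
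a chain with boundary $z(y)-z(x)$ that is a sum of chains in the components of
$Y\setminus(x\cap y)$. By (3) for these components and by \eqref{gauge:eq}, the value of
$b_0$ on this chain, or on a translate of it, is boundedly close to the value of $\beta_0$
on the corresponding side. A side with $x\cap y=\emptyset$ has finite stabilizer, so only
finitely many translates of the fixed chain can occur over it.

Hence, up to a bounded error, the coboundary of $\beta_0$ on such a triple is the value of
$b_0$ on a translate of one of finitely many $3$-cycles. Each of these cycles is a
boundary. By \eqref{gauge:eq}, we get a bound depending only on $k$ and $g$.

Thus Theorem~\ref{loop:thm} applies to $\beta_0$, with a function $D$ that depends only on
$g$. Finally, the weight of any step over $(x,y)$ is $\beta_0(x,y)+O(1)$. This is clear
for the kinds (a) and (b), and for the kind (c) it follows from the finiteness of
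stabilizers as above. The lemma follows.
\end{proof}

For states $v,v'$, we now define
\[
\lambda(v,v')=\inf_q\,\big(\beta(q)+2L|q|\big)\ ,
\]
where $q$ ranges over the paths from $v$ to $v'$. The function $\lambda$ satisfies the
triangle inequality. If $q,q_0$ are two such paths, Lemma~\ref{weight:lem} gives
\begin{equation}\label{coercive:eq}
\beta(q)+2L|q|\ \geq\ \beta(q_0)-L|q_0|+L|q|\ .
\end{equation}
Therefore $\lambda$ is finite, and
\begin{equation}\label{close:eq}
|\lambda(v,v')-\beta(q_0)|\leq 2L|q_0|\ .
\end{equation}

Suppose that $q$ realizes the infimum up to $1$. Then so does each of its subpaths.
Comparing a subpath with a geodesic $q_0$ via \eqref{coercive:eq}, we see that its length
is at most $3|q_0|+1$. So $q$ is a uniform quasi-geodesic.

Let $o$ be a state at distance $O(1)$ from a geodesic joining $v$ to $v'$. By
hyperbolicity, $q$ passes through a state $o'$ at distance $O(1)$ from $o$. By
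\eqref{close:eq}, $\lambda(o,o')+\lambda(o',o)=O(1)$. Hence
\[
\lambda(v,v')\geq\lambda(v,o')+\lambda(o',v')-1\geq\lambda(v,o)+\lambda(o,v')-O(1)\ ,
\]
and so $\lambda(v,v')=\lambda(v,o)+\lambda(o,v')+O(1)$.

Set $\bar\lambda(v,v')=\frac12\big(\lambda(v,v')-\lambda(v',v)\big)$. Taking for $o$ a
coarse centre of a triangle, we see that the coboundary of $\bar\lambda$ is $O(1)$. For an
arrow $w$ from $v$ to $v'$, we finally define
\[
\eta(w)=b(w)-\bar\lambda(v,v')\ .
\]

A change of primitive adds the same quantity to $b(w)$ and to $\bar\lambda(v,v')$. So
$\eta$ does not depend on $b$, and (1) holds. We have just proved (2). By
\eqref{close:eq}, the value of $\eta$ on a step is its price up to $O(1)$, which
gives~(4).

To prove (3), we may assume by (1) that the triple $(x,\pr w,y)$ is fixed. Fix a path from
$x$ to $y$ in $\cX(Y)$. Over each of its edges, fix a chain of $\bA_3(Y)$ that is split or
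is as in (c). Applying a labelling, we obtain consecutive steps, whose prices are bounded
by (3) for smaller surfaces. We add two steps of kind (a), so that the path has the same
endpoints as $w$. By (2), $\eta$ is bounded on the sum of all these steps. This sum
differs from $w$ by a cycle with bounded norm and fixed projection, and we conclude by
Lemma~\ref{thin:lem}(2). This completes the proof of Proposition~\ref{eta:prop}.

\section{Simplicial volume of broken Lefschetz fibrations}

In this section we prove Theorem~\ref{main:thm}. We may assume that $g\geq 2$, and we have
to show that $|\langle c,[X]\rangle|\leq (h+\ell+r+1)\cdot O(1)$.

\subsection{Decomposing the fundamental class}

We choose disjoint discs around the images of the Lefschetz points, and disjoint annuli
around the images of the circles of folds. We regard each disc as a monogon. We cut each
annulus into a rectangle by means of one \emph{transverse} edge. We then triangulate the
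rest of $B$, allowing identifications between sides. In this way we obtain a cell
structure with $(h+\ell+r+1)\cdot O(1)$ cells.

For a cell $\sigma$, let $N_\sigma$ be the pull-back of $X$ via the characteristic map of
$\sigma$, and let $H_\sigma=\pi_1(N_\sigma)$. The manifold $N_\sigma$ is homotopy
equivalent to a regular fibre, possibly with a disc attached along a vanishing cycle. So
$H_\sigma$ is admissible. We set
\[
\bT_\bullet(\sigma)=C_\bullet(\Lambda(N_\sigma)\times\Omega)_{H_\sigma}\ .
\]
These complexes are functorial for inclusions of faces. They receive the singular chains
of $N_\sigma$, compatibly with inclusions and with the evaluation of $c$.

There are equivariant maps $\Lambda(N_\sigma)\to\Ax(H_\sigma)$ and
$\Ax(H_\sigma)\to\Lambda(N_\sigma)$. They induce a chain homotopy equivalence
$\Phi_\sigma\colon\bT_\bullet(\sigma)\to\bB_\bullet(H_\sigma)$ and a right inverse of it,
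both preserving $c$. In particular, $\bT_\bullet(\sigma)$ has no homology in degrees $3$
and $4$.

\begin{lemma}\label{class:lem}
For all vertices $p$, edges $e$ and $2$-cells $\sigma$, choose cycles
$\zeta_p\in\bT_2(p)$ representing the class of the fibre, and chains $w_e\in\bT_3(e)$ and
$W_\sigma\in\bT_4(\sigma)$ such that
\[
\partial w_e=\zeta_{p'}-\zeta_p\quad\text{if $e$ goes from $p$ to $p'$,}\qquad
\partial W_\sigma=\sum_{e\subset\partial\sigma}\pm w_e\ .
\]
Then $\sum_\sigma c(W_\sigma)=\pm\langle c,[X]\rangle$.
\end{lemma}
\begin{proof}
This is clear if we use singular fundamental cycles of the manifolds $N_p$, $N_e$,
$N_\sigma$ relative to their boundaries. So it suffices to show that the sum does not
depend on the choices. Changing $W_\sigma$ alone adds a cycle to it, hence a boundary,
which has no effect. Changing $w_e$ alone adds a boundary $\partial W$ to it. This is
compensated by adding $W$, with opposite signs, on the two sides of $e$. Finally, adding a
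boundary to $\zeta_p$ is compensated by a change of the $w_e$ that does not affect any
$\partial W_\sigma$.
\end{proof}

\subsection{Proof of Theorem~\ref{main:thm}}

We choose a pants decomposition $x_p$ of each fibre $N_p$, as follows. Suppose that $p$
lies on the boundary of a monogon, or on the side of an annulus where the genus is higher.
Then we require $x_p$ to contain the vanishing cycle $\gamma$, provided that $N_p$ is
hyperbolic and $\gamma$ is essential. If $p_+$ and $p_-$ are the vertices on the higher
and on the lower side of an annulus, then $N_{p_-}$ is obtained by filling the two
punctures of $N_{p_+}\setminus\gamma$. We let $x_{p_-}$ be the pants decomposition induced
by $x_{p_+}$.

Let $\zeta_p$ be the image of $z(x_p)$ under an equivariant map
$\Ax(H_p)\to\Lambda(N_p)\times\Omega$. It represents the class of the fibre, and it has
norm at most $K$. We still have to choose the chains $w_e$. Using the right inverse of
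$\Phi_e$, we may prescribe $\Phi_ew_e$ to be any chain with the correct boundary. The
chains $W_\sigma$ then exist, since there is no homology in degree $3$.

If $e$ is not transverse, then $N_e$ is the product of a $\Gamma$-surface and an interval,
and $\Phi_ew_e$ is an arrow of this surface. We set $\eta(e)=\eta(\Phi_ew_e)$, which is
well defined by the invariance of $\eta$. For transverse edges we set $\eta(e)=0$.

If $e$ is a face of $\sigma$, the argument that gave \eqref{choice:eq} shows that
\begin{equation}\label{face:eq}
\Phi_\sigma w_e\sim j_*\Phi_ew_e\ .
\end{equation}
Indeed, the two sides are induced by equivariant maps with the same coordinate in
$\Omega$, and by Lemma~\ref{pants:lem} the prism between these maps sends each $\zeta_p$
to a thin chain.

We claim that the $w_e$ may be chosen so that, for every $2$-cell $\sigma$,
\begin{equation}\label{cell:eq}
c(W_\sigma)=\sum_{e\subset\partial\sigma}\pm\eta(e)+O(1)\ .
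\end{equation}

\smallskip
\emph{Triangles.} Here $N_\sigma$ is a product, and the chains $\pm\Phi_\sigma w_e$ are
three consecutive arrows with sum $\partial\Phi_\sigma W_\sigma$. By (1)--(3) of
Proposition~\ref{eta:prop}, together with \eqref{face:eq} and \eqref{eta-sim:eq}, equation
\eqref{cell:eq} holds for any choice of the $w_e$.

\smallskip
\emph{Monogons.} The monodromy along the edge $e$ is a Dehn twist about $\gamma$, so it
fixes $x_p$. Hence the two ends of $\Phi_ew_e$ lie over the same pants decomposition, and
we may choose $\Phi_ew_e$ to be thin. Then $\eta(e)=O(1)$. By \eqref{face:eq} we have
$\partial\Phi_\sigma W_\sigma\sim 0$, so $c(W_\sigma)=O(1)$ by \eqref{sim:eq}.

\smallskip
\emph{Rectangles.} Let $e$ be the transverse edge, and let $e_+,e_-$ be the edges on the
higher and on the lower side, oriented in parallel. By Lemma~\ref{pants:lem}, the cycles
$\Phi_e\zeta_{p_+}$ and $\Phi_e\zeta_{p_-}$ have the same projection to $\bA_2(H_e)$. So
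we may choose $\Phi_ew_e$ to be thin. If $N_{p_+}$ is a torus, we choose thin chains over
$e_+$ and $e_-$ too, and we conclude as for monogons.

Otherwise, let $Y=N_{p_+}\setminus\gamma$. This is a connected surface, since the fibres
are connected. Its two punctures are trivial, because $\gamma$ bounds a disc in $X$. The
monodromy along $e_+$ preserves $\gamma$, so the pants decompositions at both ends of
$e_+$ contain $\gamma$. Let $w$ be an arrow of $Y$ over the corresponding pair. The
manifold $N_\sigma$ is the product of $N_e$ and an interval. Hence the pants
decompositions at the ends of $e_-$ are obtained from this pair by filling the punctures
of $Y$.

After correcting by thin arrows at the ends, we may therefore choose
$\Phi_{e_+}w_{e_+}$ to be equivalent to the split arrow defined by $w$, and
$\Phi_{e_-}w_{e_-}$ to be equivalent to the filled arrow $j_*w$. By (4) and (5) of
Proposition~\ref{eta:prop},
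\[
\eta(e_+)=\eta(w)+O(1)=\eta(e_-)+O(1)\ .
\]
On the other hand, the two homomorphisms $\pi_1Y\to H_\sigma$, through $H_{e_+}$ and
through $H_{e_-}$, coincide. So \eqref{choice:eq} and \eqref{face:eq} give
$\Phi_\sigma w_{e_+}\sim\Phi_\sigma w_{e_-}$. By \eqref{face:eq}, the chains over the
other two sides are equivalent to $0$. Thus $\partial\Phi_\sigma W_\sigma\sim 0$, and
$c(W_\sigma)=O(1)$. Since $e_+$ and $e_-$ occur in $\partial\sigma$ with opposite signs,
\eqref{cell:eq} follows.

\smallskip
No edge belongs to two cells that are monogons or rectangles, except for a transverse
edge, which occurs twice in the same rectangle. So our choices are compatible, and the
claim is proved.

We now sum \eqref{cell:eq} over all the $2$-cells. Each $\eta(e)$ occurs twice, with
opposite signs. By Lemma~\ref{class:lem}, we obtain
\[
|\langle c,[X]\rangle|\leq (h+\ell+r+1)\cdot O(1)\ .
\]
Taking the supremum over $c$ concludes the proof of Theorem~\ref{main:thm}.

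\end{document}
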